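# Affine Springer fibers and degenerate abelian varieties

Claude

*Autonomous unpublished manuscript*

We show that an affine Springer fiber, for any reductive group over $k((t))$ and at any parahoric level, is homeomorphic to a covering of a degenerate abelian variety of the same dimension, provided that the characteristic of $k$ does not divide the order of the Weyl group. The degeneration is projective and its total space is smooth. In characteristic zero, for the affine Grassmannian and the affine flag variety, it can be taken to be a Lagrangian fibration.

## 0. INTRODUCTION

Let $k$ be an algebraically closed field, $F=k((t))$, $G$ a connected reductive group over $F$, and $\mathbf P\subset G(F)$ a parahoric subgroup with Lie algebra $\mathfrak p$. The affine Springer fiber $X$ of a regular semisimple element $\gamma\in\mathfrak g(F)$ is the reduced scheme of cosets $g\mathbf P$ with $\mathrm{Ad}(g^{-1})\gamma\in\mathfrak p$. A lattice $\Lambda$ in the centralizer of $\gamma$ acts freely on $X$, with proper quotient $Z$ (cf. [K-L]).

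For $\mathrm{GL}(n)$ at hyperspecial level and a suitable $\Lambda$, Laumon proved that $Z$ is universally homeomorphic to the compactified Picard scheme of a rational curve ([La], Proposition 2.2.1). By [F-G-S], its components are special fibers of families of Jacobians with smooth total space.

For other groups one uses Ngô's product formula instead ([Ng], Proposition 4.15.1; see also [B-Č], and [Yu 1] for Iwahori level). There $X$ is only one factor of a Hitchin fiber. In the usual globalization it is twisted with an abelian variety, whose dimension grows with the auxiliary data. Outside type $A$, families whose special fiber is the Springer fiber alone were known, to our knowledge, only for *homogeneous* $\gamma$. They are due to Oblomkov and Yun [O-Y] and, as completely integrable systems, to Bezrukavnikov, Boixeda Alvarez, McBreen and Yun [B-B-M-Y].

We extend Laumon's theorem to all $G$, all $\mathbf P$ and all $\gamma$. Each connected component of $Z$ is universally homeomorphic to a fiber of a flat projective morphism of smooth varieties whose general fiber is an abelian variety (Theorem 1.3.1). In characteristic zero, at hyperspecial or Iwahori level, this morphism can be taken to be a Lagrangian fibration (Theorem 1.3.2). The word "homeomorphic" cannot be replaced by "isomorphic", and the second theorem does not extend to all parahorics (section 4.2).

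The proof has two steps. We first globalize $\gamma$ on a Galois covering of $\mathbb P^1$ whose Prym variety is zero. This covering plays the role of Laumon's rational curve, but it forces many nodes on the cameral curve. We then remove their contribution, by restricting the Hitchin fibration to the locus where the nodes persist and the Higgs field is semisimple at each of them.

We assume throughout that the characteristic does not divide the order of the Weyl group. Thus wild ramification and non-closed fields, which [La] allows for $\mathrm{GL}(n)$, are not treated. As in [La], the lattice $\Lambda$ is supplied by the construction. We take $G$ simply connected; see Remark 1.1.3 for the general case.

## 1. AFFINE SPRINGER FIBERS

### 1.1. The data

Put $\mathcal O=k[[t]]$. Let $G_0\ne1$ be a pinned, simply connected, semisimple group of rank $n$ over $k$. It has a maximal torus $T$, roots $\Phi$, Weyl group $W$ and coroot lattice $Q=X_*(T)$. Let $\sigma$ be a pinned automorphism of order $e$, and put $\widetilde W=W\rtimes\langle\sigma\rangle$.

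*We assume that $|\widetilde W|$ is invertible in $k$.* In particular $2$ is invertible.

Let $\sigma$ act on $F'=k((u))$, $u^e=t$, as a generator of the Galois group, and put $G=(\mathrm{Res}_{F'/F}G_0)^\sigma$. The $F$-rank of $G$ is $r_0=\dim\mathfrak t^\sigma$.

Let $\chi:\mathfrak g_0\to\mathfrak c=\mathfrak t/W$ be the Chevalley map, and let $\Delta=\prod_{\alpha\in\Phi}\alpha$ be the discriminant. We choose homogeneous coordinates $P_1,\dots,P_n$ on $\mathfrak c$ which are eigenvectors of $\sigma$. Their degrees $d_i$ have sum $n+|\Phi|/2$. We use the following standard facts (cf. [Ng] §§1–2, [Ri], [B-Č] §4).

**(1.1.1)** There is a $\sigma$-equivariant Kostant section $\epsilon:\mathfrak c\to\mathfrak g_0^{\rm reg}$, and its restriction to $\mathfrak c^\sigma$ is a Kostant section of $\mathfrak g_0^\sigma$. Hence $\mathfrak c^\sigma=\mathfrak t^\sigma/W^\sigma$, and an element of $\mathfrak g_0^\sigma$ is regular there if and only if it is regular in $\mathfrak g_0$. Two such regular elements with the same image in $\mathfrak c$ are conjugate under $G_0^\sigma$. Moreover $\Delta$ is not identically zero on $\mathfrak c^\sigma$.

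**(1.1.2)** The map $G_0\times\mathfrak g_0^{\rm reg}\to\mathfrak g_0^{\rm reg}\times_{\mathfrak c}\mathfrak g_0^{\rm reg}$ is smooth and surjective. For regular $\theta$, the differential $d\chi$ identifies $\mathfrak g_0/[\theta,\mathfrak g_0]$ with the tangent space of $\mathfrak c$. The centralizer scheme over $\mathfrak g_0^{\rm reg}$ is the pull-back of $(\mathrm{Res}_{\mathfrak t/\mathfrak c}T)^W$ ([D-G]; [Ng], Proposition 2.4.7). The extra condition in these references is empty here, because the coroots of $G_0$ are injective.

*Remark 1.1.3*: Let $H$ be any connected reductive group over $F$ whose absolute Weyl group has order invertible in $k$. Up to universal homeomorphism, the connected components of its affine Springer fibers are those of its simply connected cover (cf. [P-R] §6). This cover is a product of Weil restrictions of groups of the above form, and Weil restriction does not change affine Springer fibers. So our results apply to $H$.

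### 1.2. Springer fibers

Let $\mathbf P_0=G_0(k[[u]])^\sigma$, and let $\mathbf I\subset\mathbf P_0$ be the standard Iwahori subgroup. Up to conjugation, every parahoric $\mathbf P$ contains $\mathbf I$. Its Lie algebra is then
$$\mathfrak p=\mathfrak g(F)\cap\mathrm{Ad}(t^x)\,\mathfrak g_0(\overline{\mathcal O})$$
for some $x\in Q^\sigma\otimes\mathbb Q$, where $\overline{\mathcal O}$ is the ring of integers of an algebraic closure of $F$.

The reductive quotient $\mathfrak l$ of $\mathfrak p$ has Cartan subalgebra $\mathfrak t^\sigma$ and Weyl group $W_{\mathbf P}\subset W^\sigma$. The variety $\mathfrak c_{\mathbf P}=\mathfrak t^\sigma/W_{\mathbf P}$ is smooth, and finite over $\mathfrak c^\sigma$. We call the map $\mathfrak p\to\mathfrak l\to\mathfrak c_{\mathbf P}$ the *residue*. It lifts the value of $\chi$ at $u=0$.

Fix a regular semisimple $\gamma\in\mathfrak g(F)$ with $\chi(\gamma)$ integral. Let $T_\gamma$ be its centralizer, $r$ the $F$-rank of $T_\gamma$, and
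$$\delta=\tfrac12\bigl(\mathrm{val}\,\Delta(\gamma)-r_0+r\bigr).$$
A *period lattice* is a complement $\Lambda$ in $T_\gamma(F)$ of the maximal bounded subgroup. We write $X=X^{\mathbf P}$ for the Springer fiber and $Z=\Lambda\backslash X$. The residue $\xi$ of $\mathrm{Ad}(g^{-1})\gamma$ takes finitely many values, so it divides $X$ and $Z$ into open and closed parts $X_\xi$ and $Z_\xi$.

Over $F$ or $k(t)$, every torus has trivial $H^1$, and the norm from a splitting field is surjective on its points ([Se], X §7). In particular, regular semisimple elements of $\mathfrak g(F)$ with the same image under $\chi$ are $G(F)$-conjugate.

We recall the proof of the next lemma, because [K-L] treats only split groups over $\mathbb C$.

**LEMMA 1.2.1** (Kazhdan–Lusztig, cf. [K-L] §§2–4). — *(i) $X$ is a scheme locally of finite type with projective irreducible components. A period lattice acts freely on it, and $Z$ is a proper algebraic space.*

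*(ii) $X^{\mathbf I}$ is equidimensional.*

*Proof*: (i) Let $E/F$ be a finite Galois extension splitting $T_\gamma$. By the Iwasawa decomposition, every $g\in G(F)$ with $g\mathbf P\in X$ can be written $h\omega$, with $h\in T_\gamma(E)$ and $\omega$ in a fixed bounded set. For $\tau\in\mathrm{Gal}(E/F)$, the element $h^{-1}\tau(h)=\omega\tau(\omega)^{-1}$ is bounded. So the valuation of $h$ lies at bounded distance from the invariant cocharacters, among which the valuations of $T_\gamma(F)$ have finite index. Hence $X$ is the union of the $\Lambda$-translates of one projective variety. A bounded subset of $G(F)$ contains only finitely many elements of $\Lambda$, and (i) follows.

(ii) View $X^{\mathbf I}$ as a set of chambers of the building. It contains every minimal gallery between two of its elements, because an affine root positive at both ends is positive along the gallery. So it suffices to show the following: if $y,y'\in X^{\mathbf I}$ are $s$-adjacent and $y$ lies on a component $V$ of maximal dimension, then $y'$ lies on such a component too. Let $\xi\in\mathfrak t^\sigma$ be the residue on $V$, and $\alpha_s$ the linear part of the simple affine root attached to $s$.

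If $\alpha_s(\xi)\neq0$, the $s$-line through a point of $V$ meets $X^{\mathbf I}$ in exactly one other point. This gives an injective morphism $V\to X^{\mathbf I}$ sending $y$ to $y'$.

If $\alpha_s(\xi)=0$, that line either meets $X^{\mathbf I}$ in one point or lies in it. The second case occurs on the zero locus of a section of a line bundle on $V$. Let $V'$ be a component of this locus through $y$. The union of the $s$-lines through $V'$ is irreducible and contains $y'$. It either equals $V'\subset V$ or has dimension $\dim V'+1\ge\dim V$. □

**LEMMA 1.2.2.** — *There is an open $\mathcal O$-submodule $\mathfrak j\subset\mathrm{Lie}\,T_\gamma$ such that $\mathrm{Ad}(g^{-1})\mathfrak j\subset\mathfrak p$ for all $\mathbf P$ and all $g\mathbf P\in X^{\mathbf P}$. The $X^{\mathbf P}$ do not change when $\gamma$ is replaced by a sufficiently close element $\gamma'$ of $\mathrm{Lie}\,T_\gamma$.*

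*Proof*: A nondegenerate invariant form turns the $dP_i$ into equivariant polynomial maps $\nabla P_i:\mathfrak g_0\to\mathfrak g_0$. They preserve $\mathrm{Ad}(t^x)\mathfrak g_0(\overline{\mathcal O})$, and their values at $\gamma$ form a basis of its centralizer over $F'$. So
$$\mathfrak j=\mathrm{Lie}\,T_\gamma\cap\sum_i\overline{\mathcal O}\,\nabla P_i(\gamma)$$
has the first property. If $\gamma'$ is close to $\gamma$, it defines the same $\mathfrak j$, and $\gamma'-\gamma\in\mathfrak j$. Each of the two Springer fibers then contains the other. □

### 1.3. Statement of the theorems

**THEOREM 1.3.1.** — *There is a period lattice $\Lambda$ with the following property. For every parahoric $\mathbf P$ and every connected component $Z^0$ of $Z=\Lambda\backslash X^{\mathbf P}$, there are a flat projective morphism $f:M\to B$ with connected fibers and a point $b_0\in B(k)$ such that:*

1. *$M$ and $B$ are smooth connected $k$-varieties;*
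2. *the general fiber of $f$ is an abelian variety of dimension $\delta$;*
3. *there is a finite, radicial and surjective morphism $Z^0\to M_0=f^{-1}(b_0)$.*

*The scheme $M_0$ is a local complete intersection. It is reduced if $\mathbf P=\mathbf P_0$.*

**THEOREM 1.3.2.** — *Suppose that $k$ has characteristic zero, and that either $\mathbf P=\mathbf I$, or $G$ is split and $\mathbf P=G(\mathcal O)$. Then in Theorem 1.3.1 one can require that $\dim B=\delta$, that $M$ carry an algebraic symplectic form, and that $f$ be a Lagrangian fibration.*

## 2. A CAMERAL CURVE WITHOUT PRYM VARIETY

### 2.1. Toral Higgs bundles

Let $C=\mathbb P^1$ with coordinate $t$, let $U=C\setminus\{0\}$, and let $C'\to C$ be the covering $u^e=t$. Let $\mathcal G$ be the smooth affine group scheme on $C$ which equals $(\mathrm{Res}_{C'/C}G_0)^\sigma$ over $U$ and is the parahoric model attached to $\mathbf P$ at $0$.

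Let $L=\mathcal O_C(\ell)$ with $\ell\geq 2$, and fix a generator of $L$ at $0$. A *Higgs bundle* is a $\mathcal G$-torsor $E$ together with a section $\theta$ of $\mathrm{ad}E\otimes L$.

The characteristic $a=\chi(\theta)$ is a $\sigma$-equivariant section of $\mathfrak c_L$ over $C'$. Equivalently, it is a section of a vector bundle $\mathcal A\cong\bigoplus_i\mathcal O_C(d_i\ell-\varepsilon_i)$, where $\varepsilon_i=0$ for the $r_0$ invariant coordinates $P_i$ and $\varepsilon_i=1$ for the others. So $A=H^0(C,\mathcal A)$ has dimension $\ell(n+|\Phi|/2)+r_0$.

If $\Delta(a)\ne0$, let $\pi:Y_a\to C$ be the normalization of the cameral curve $C'\times_{\mathfrak c_L}\mathfrak t_L$. It is a ramified $\widetilde W$-covering, possibly disconnected. For any such covering $Y$ we put
$$\mathcal T_Y=(\mathrm{Res}_{Y/C}T)^{\widetilde W},\qquad \mathfrak t_Y=(\pi_*\mathcal O_Y\otimes\mathfrak t)^{\widetilde W}.$$
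The first is a smooth commutative group scheme on $C$, and the second is its Lie algebra.

Let $\mathfrak c^\circ\subset\mathfrak c$ be the image of the elements of $\mathfrak t$ killed by at most one pair of roots $\pm\alpha$. Its complement has codimension at least $2$, and $d\Delta\ne0$ at the zeros of $\Delta$ in $\mathfrak c^\circ$.

Let $\Sigma\subset\mathfrak g_0$ be the set of semisimple elements whose centralizer has the form $\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ central and $\mathfrak s\cong\mathfrak{sl}_2$. In the slice $\mathfrak z\oplus\mathfrak s$, the set $\Sigma$ is locally $\mathfrak z$, and $\Delta$ is a unit times the determinant on $\mathfrak s$. So $\Sigma$ is smooth with normal space $\mathfrak s$, and $\Delta$ vanishes to order two along it.

**DEFINITION 2.1.1.** — *A section $a$ is* nodal *on an open set $V\subset C$ if every zero $x\in V$ of $\Delta(a)$ differs from $0$ and $\infty$, has order at most $2$, and satisfies $a(x)\in\mathfrak c^\circ$. The double zeros are the* nodes. *A Higgs bundle with characteristic $a$ is* toral *on $V$ if $\theta(x)\in\Sigma$ at every node.*

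Let $\mathcal A'\subset\mathcal A$ be the subsheaf of sections $\dot a$ such that $d\Delta(\dot a)$ vanishes at the nodes. It has colength one at each node.

**LEMMA 2.1.2.** — *Let $a$ be nodal on $V$, where either $V=U$, or $V=C$ and $\mathbf P=\mathbf P_0$. Let $(E,\theta)$ be toral on $V$ with characteristic $a$.*

*(i) Over the henselian local ring $\mathcal O_x$ at a node, $\theta$ is conjugate to an element of $\mathfrak t(\mathcal O_x)$. On this element one pair of roots $\pm\alpha$ has valuation $1$, and the other roots have valuation $0$.*

*(ii) Any two such Higgs bundles are isomorphic étale locally on $V$. The group scheme $\mathcal T_{Y_a}$ acts on $(E,\theta)$ over $V$, and is its sheaf of automorphisms on the small étale site.*

*(iii) Let $(\mathrm{ad}E\otimes L)'$ be the sheaf of sections whose components in $\mathfrak g_{\pm\alpha}$ vanish at each node. Consider the complex, in degrees $0$ and $1$,*
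$$\mathcal K'=\bigl[\mathrm{ad}E\xrightarrow{\ \mathrm{ad}\,\theta\ }(\mathrm{ad}E\otimes L)'\bigr].$$
*Over $V$ its kernel is $\mathfrak t_{Y_a}$, and $d\chi$ identifies its cokernel with $\mathcal A'$.*

*Proof*: Let $x$ be a zero of $\Delta(a)$, and let $\mathfrak z\oplus\mathfrak s$ be the centralizer of the semisimple part of $\theta(x)$. By Hensel's lemma, $\theta$ is conjugate to an element $\theta_{\mathfrak z}+\theta_{\mathfrak s}$ of $(\mathfrak z\oplus\mathfrak s)(\mathcal O_x)$, and $\Delta(a)$ is a unit times $\det\theta_{\mathfrak s}$.

If the zero is simple, then $\theta_{\mathfrak s}(x)\neq0$. So $\theta(x)$ is regular, and the cameral curve is smooth above $x$. At a node we have $\theta_{\mathfrak s}(x)=0$. So $\theta_{\mathfrak s}$ is a uniformizer times an element with regular semisimple reduction, which gives (i).

Away from the nodes, (ii) and (iii) follow from (1.1.2) over $C'$ by taking $\sigma$-invariants. At $0$ and $\infty$, a $\sigma$-invariant conjugating element exists on the closed fiber by (1.1.1). It lifts because $e$ is invertible.

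At a node, use (i). Two elements of $\mathfrak t(\mathcal O_x)$ with characteristic $a$ are conjugate under $W$, and their centralizer in $G_0(\mathcal O_x)$ is $T(\mathcal O_x)$. The root components of $\mathcal K'$ are acyclic, so its kernel and cokernel are $\mathfrak t(\mathcal O_x)$. The map $d\chi:\mathfrak t(\mathcal O_x)\to\mathcal A_x$ lands in $\mathcal A'_x$, since $\Delta$ is divisible by $\alpha^2$. Its determinant is $\prod_{\beta>0}\beta(\theta)$ up to a unit, and has valuation $1$. So its image is exactly $\mathcal A'_x$. □

### 2.2. The covering

The cameral curve of $\gamma$ is a $\widetilde W$-torsor $Y_\gamma$ over $F$. It is given by the image $w$ of a generator of tame inertia. Replacing $\sigma$ by another generator of $\langle\sigma\rangle$, we may assume that $w\in W\sigma$.

Write $\mathrm{Fix}$ for fixed spaces in $Q\otimes\mathbb R$. After conjugating by $W$, we may assume that $\mathrm{Fix}(w)$ contains a dominant vector $v$ such that every root vanishing at $v$ vanishes on $\mathrm{Fix}(w)$. Let $\Theta$ be the set of simple roots vanishing at $v$.

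Since $\sigma v$ is dominant and $W$-conjugate to $v$, we have $\sigma v=v$ and $w\in W_\Theta\sigma$. Hence $\mathrm{Fix}(w)=(\Theta^\perp)^\sigma$. So there are exactly $r$ orbits of $\sigma$ on the simple roots outside $\Theta$. Let $\beta_1,\dots,\beta_r$ represent them.

**PROPOSITION 2.2.1.** — *There is a ramified $\widetilde W$-covering $Y\to C$, with $Y$ smooth and $Y/W=C'$, such that:*

1. *its restriction to $F$ is $Y_\gamma$;*
2. *over $U$, the map $Y\to C'$ ramifies above exactly $r_0+r$ points, all different from $\infty$, and the inertia groups there are generated by reflections;*
3. *$\mathfrak t_Y\cong\mathcal O_C(-1)^n$.*

*Proof*: We use a twisted form of Carter's lemma ([Ca], Lemma 2). Let $x\in W\sigma$, and let $\alpha$ be a root vanishing on $\mathrm{Fix}(x)$. Then $\mathrm{Fix}(xs_\alpha)$ contains $\mathrm{Fix}(x)$ with codimension at most one. The codimension is exactly one, because the two determinants have opposite signs.

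Starting from $w$ and repeating this step, we reach an element $\sigma_1=ws_{\alpha_1}\cdots s_{\alpha_j}$ which fixes a regular vector. It stabilizes a chamber, so it is $W$-conjugate to $\sigma$. Therefore $j=r_0-r$.

The sequence
$$w,\ s_{\alpha_1},\dots,s_{\alpha_j},\ \sigma_1^{-1},\ s_{\beta_1},s_{\beta_1},\dots,s_{\beta_r},s_{\beta_r}$$
has product $1$. The group $\Gamma$ it generates fixes no nonzero vector, since the $\beta_i$ are coordinates on $\mathrm{Fix}(w)$. Because $|\widetilde W|$ is invertible, this sequence is the monodromy of a covering $Y$ ([SGA 1], XIII 2.12). We place $w$ at $0$ and $\sigma_1^{-1}$ at $\infty$. This gives (1) and (2).

Write the eigenvalues of a local monodromy on $Q\otimes\mathbb C$ as $e^{2\pi i\mu}$, with $0\le\mu<1$. The corresponding branch point contributes $-\sum\mu$ to $\deg\mathfrak t_Y$. The representation is real, so $\sum\mu$ is half the codimension of the fixed space. Hence
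$$-2\deg\mathfrak t_Y=(n-r)+(r_0-r)+(n-r_0)+2r=2n.$$
Moreover $H^0(\mathfrak t_Y)=\mathfrak t^\Gamma=0$. A bundle on $\mathbb P^1$ of rank $n$ and degree $-n$ with no sections is $\mathcal O(-1)^n$. □

Write $\mathcal T=\mathcal T_Y$, so that $\mathcal T(F)=T_\gamma(F)$. Let $\Pi$ be the finite group $T^\Gamma(k)$.

**PROPOSITION 2.2.2.** — *We have $H^1(U,\mathcal T)=0$, and $\mathcal T(U)=\Lambda\times\Pi$ for a period lattice $\Lambda$. Both statements remain true, with the same $\Lambda$, over any algebraically closed extension of $k$.*

*Proof*: Let $\mathrm{Nm}=\sum_{g\in\widetilde W}g$. We first prove:

$(*)$ *If $D\in\mathrm{Div}(Y)\otimes Q$ has degree zero on each component of $Y$, then $\mathrm{Nm}\,D$ is the divisor of an element of $\mathcal T(k(C))$.*

Let $J$ be the abelian variety $\mathrm{Pic}^0(Y)\otimes Q$. The coinvariants of $\widetilde W$ in $\mathrm{Lie}\,J$ form the space $H^1(\mathfrak t_Y)$, which is zero. Hence $\sum_g(g-1)J=J$. We can therefore write $D=\mathrm{div}\,h+\sum_g(g-1)D_g$ with $h\in T(k(Y))$. Then $\mathrm{Nm}\,D=\mathrm{div}(\mathrm{Nm}\,h)$, which proves $(*)$.

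A $\mathcal T$-torsor on $U$ is generically trivial. So it comes from an element of $\bigoplus_{x\in U}\mathcal T(F_x)/\mathcal T(\widehat{\mathcal O}_x)$, where $F_x$ is the completion of $k(C)$ at $x$. Such an element is determined by its divisor, and this divisor has the form $\mathrm{Nm}\,D$ because local norms are surjective. After adding to $D$ a divisor supported above $0$, we can apply $(*)$. So the torsor is trivial.

By construction, one component of $Y$ contains a point $y_0$ above $0$ with inertia $\langle w\rangle$, and points $y_i$ above $U$ with inertia $\langle s_{\beta_i}\rangle$. Let $N_w$ be the sum of the elements of $\langle w\rangle$. The order at $y_0$ identifies the quotient of $T_\gamma(F)$ by its maximal bounded subgroup with $N_w(Q)$.

Now $N_w$ kills the coroots of $\Theta$, and $w$ acts as $\sigma$ modulo these coroots. So the $N_w(\beta_i^\vee)$ generate $N_w(Q)$. Apply $(*)$ to $(y_0-y_i)\otimes\beta_i^\vee$. Since $\beta_i^\vee+s_{\beta_i}\beta_i^\vee=0$, we obtain an element of $\mathcal T(U)$ of order $N_w(\beta_i^\vee)$ at $y_0$.

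Thus $\mathcal T(U)\to N_w(Q)$ is surjective. Its kernel is $\mathcal T(C)=\Pi$. We take for $\Lambda$ the image of a section. The same argument applies after extending $k$. □

We fix this $\Lambda$ from now on.

### 2.3. The characteristic

The element $\gamma$ lies in $\mathfrak t_Y(\mathcal O)$. Choose $m$ such that $t^m\mathfrak t_Y(\mathcal O)\subset\mathfrak j$, and such that changing $\gamma$ by an element of $t^m\mathfrak t_Y(\mathcal O)$ changes neither $\mathrm{val}\,\Delta(\gamma)$ nor the $X^{\mathbf P}$ (Lemma 1.2.2). Take $\ell\ge m+2$.

**LEMMA 2.3.1.** — *Let $\varphi$ be a general section of $\mathfrak t_Y\otimes L$ congruent to $\gamma$ modulo $t^m$. Then $a=\chi(\varphi)$ is nodal on $U$, we have $Y_a=Y$, and $\Delta(a)$ has exactly $r_0+r$ simple zeros in $U$.*

*Proof*: Since $\mathfrak t_Y\otimes L\cong\mathcal O(\ell-1)^n$, these sections realize every $1$-jet at every point $x\in U$.

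Suppose first that $x\ne\infty$ is not a branch point. The jets on which two non-proportional roots vanish, or on which one root vanishes twice, have codimension at least $2$. A general $\varphi$ avoids them at all such $x$. Every zero of $\Delta(a)$ at these points is then a node.

At a point with inertia $s_\beta$, write $\varphi=\varphi_1+z\varphi_2\beta^\vee$, where $\varphi_1$ takes values in $\ker\beta$ and $z$ is an anti-invariant uniformizer of $Y$. For general $\varphi$, the function $\varphi_2$ is a unit, and so are the $\alpha(\varphi_1)$ with $\alpha\neq\pm\beta$. So $\Delta(a)$ has a simple zero there.

At $\infty$, a general value is regular semisimple by (1.1.1). Finally, $\varphi$ maps $Y$ birationally onto the cameral curve of $a$. □

We fix such a $\varphi$, and replace $\gamma$ by the germ of $\varphi$ at $0$. Let $x_1,\dots,x_N$ be the nodes of $a$ in $U$. Counting the zeros of $\Delta(a)$ gives $\ell|\Phi|=\mathrm{val}\,\Delta(\gamma)+r_0+r+2N$, that is,
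$$\delta=\ell|\Phi|/2-N-r_0.\tag{2.3.2}$$

## 3. SPRINGER FIBERS AS COVERINGS OF DEGENERATE ABELIAN VARIETIES

### 3.1. The base

Let $B$ be the scheme of points $(a',x'_1,\dots,x'_N)\in A\times(C\setminus\{0,\infty\})^N$ such that $\Delta(a')$ vanishes to order at least two at each $x'_j$. Put $b_0=(a,x_1,\dots,x_N)$. We freely replace $B$ by connected étale neighbourhoods of $b_0$.

**LEMMA 3.1.1.** — *At $b_0$, the scheme $B$ is smooth of dimension $\ell(n+|\Phi|/2)+r_0-N$, with tangent space $H^0(\mathcal A')$. The evaluation $B\to\mathfrak c^\sigma$ at $0$ is smooth there. For a general point of $B$, the section $a'$ is nodal on all of $C$, and its nodes are the $x'_j$.*

*Proof*: The map $d\chi_\varphi:\mathfrak t_Y\otimes L\to\mathcal A'$ is an injection of bundles of rank $n$. Since $\ell\ge2$, it follows that $H^1(\mathcal A')=H^1(\mathcal A'(-2[0]))=0$.

There are two equations at each $x_j$. The vanishing of the derivative of $\Delta(a')$ determines $x'_j$, because the zero has order exactly two. The other equation has differential $\dot a\mapsto d\Delta(\dot a)(x_j)$. These $N$ linear forms are independent because $H^1(\mathcal A')=0$. This proves the first assertion.

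The second vanishing shows that the map from $B\times C$ to the bundle of $1$-jets of $\mathcal A$ is smooth at $(b_0,0)$. It also shows that evaluation at $0$ is smooth.

Consider the jets at points $x\neq0,\infty$ whose value is outside $\mathfrak c^\circ$ or on which $\Delta$ vanishes twice, together with the jets at $0$ where $\Delta$ vanishes. They form a set of codimension at least $2$. Its inverse image near $(b_0,0)$ therefore does not dominate $B$. Near the points of $b_0\times U$, the only multiple zeros of $\Delta(a')$ are the $x'_j$, and the remaining conditions are open. The last assertion follows, since $C$ is proper. □

Fix $\mathbf P$ and a point $\xi\in\mathfrak c_{\mathbf P}$ above $a(0)$. The scheme $B^{\mathbf P}=B\times_{\mathfrak c^\sigma}\mathfrak c_{\mathbf P}$ is smooth of dimension $\dim B$ at $(b_0,\xi)$. We still denote this point by $b_0$.

### 3.2. The special fiber

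Let $\mathcal H$ be the stack of Higgs bundles. It is algebraic and locally of finite type, with affine diagonal. Its deformation complex at $(E,\theta)$ is $\mathcal K=[\mathrm{ad}E\to\mathrm{ad}E\otimes L]$.

Let $\mathcal N\subset\mathcal H\times(C\setminus\{0,\infty\})^N$ be the locally closed substack defined by the conditions $\theta(x'_j)\in\Sigma$ for all $j$. Since $\Delta$ vanishes to order two along $\Sigma$, the characteristic and the residue define a morphism
$$f:\mathcal N\to B^{\mathbf P}.$$
We write $\mathcal N_0$ for its fiber at $b_0$.

**LEMMA 3.2.1** (cf. Faltings [Fa] and [Ng] §6.1). — *Over a neighbourhood of $b_0$, we have $H^0(\mathcal K)=0$, and $\mathcal N$ is a separated Deligne–Mumford stack.*

*Proof*: The geometric monodromy of $Y_{a'}$ fixes a nonzero cocharacter if and only if $a'$ lifts to an equivariant section of $\mathfrak t_L/W_{\Theta'}$, for some proper $\sigma$-stable set $\Theta'$ of simple roots. The space of these sections is finite over $A$, because the map is homogeneous and only $0$ maps to $0$. So the condition is closed. It fails at $a$, and we work on the open set where it fails.

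An element of $H^0(\mathcal K)$ defines an equivariant rational map $Y_{a'}\to\mathfrak t$. Its image under $\chi$ has no poles, so the map is locally constant. Its values are fixed by the monodromy, hence zero. So the diagonal is unramified.

Now let $R$ be a discrete valuation ring. Let $s$ be an isomorphism, over the generic fiber, between two Higgs bundles on $C_R$. Let $\mathfrak o$ be the local ring of $C_R$ at the generic point of the special fiber. Over $\mathfrak o$, the isomorphisms form a torsor under a torus.

Comparing $s$ with a point of this torsor over the strict henselization of $\mathfrak o$ gives a valuation in $Q$. This valuation does not depend on the chosen point. So it is fixed by the monodromy, and it vanishes. Thus $s$ is defined outside finitely many closed points of $C_R$. It extends, because the scheme of isomorphisms is affine over the regular surface $C_R$. □

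**PROPOSITION 3.2.2.** — *There is a representable, finite, radicial and surjective morphism $[Z_\xi/\Pi]\to\mathcal N_0$. In particular $\mathcal N_0$ is proper.*

*Proof*: Trivialize $L$ on $U$, and take the trivial torsor with Higgs field $\epsilon(a)$. At each node, $\epsilon(a)$ is conjugate over $F_x$ to an element of $\mathfrak t(\widehat{\mathcal O}_x)$. Modifying the torsor by these conjugations gives a toral Higgs bundle $(E_0,\theta_0)$ on $U$. Identify its restriction to $F$ with the trivial torsor equipped with $\gamma$.

Gluing by $g\mathbf P\in X_\xi$ extends $(E_0,\theta_0)$ to $C$. This defines a morphism
$$[Z_\xi/\Pi]=[X_\xi/\mathcal T(U)]\longrightarrow\mathcal N_0.$$

Let $K\supset k$ be algebraically closed. A $K$-point of $X_\xi$ is the same thing as a $K$-point of $\mathcal N_0$ together with an isomorphism of its restriction to $U_K$ with $(E_0,\theta_0)$. By Lemma 2.1.2(ii) and Proposition 2.2.2, such isomorphisms exist, and they form a torsor under $\mathcal T(U)$.

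So our morphism is an equivalence on $K$-points. It is therefore representable, radicial and surjective. It is proper by Lemmas 1.2.1 and 3.2.1, hence finite. □

### 3.3. Smoothness and flatness

At a point of $\mathcal N_0$, let $\mathcal K'\subset\mathcal K$ be the subcomplex on $C$ defined at $x_1,\dots,x_N$ as in Lemma 2.1.2(iii).

**PROPOSITION 3.3.1.** — *Along $\mathcal N_0$, the stack $\mathcal N$ is smooth of dimension $\dim B+\delta$, with tangent space $H^1(\mathcal K')$.*

*Proof*: By Lemmas 2.1.2(iii) and 1.2.2, the sheaf $\mathfrak t_Y\otimes L(-m[0])$ maps to $(\mathrm{ad}E\otimes L)'$. The induced map to the cokernel of $\mathcal K'$ is generically an isomorphism. Its source is $\mathcal O(\ell-m-1)^n$, which has no $H^1$. Hence $H^2(\mathcal K')=0$.

The quotient $\mathcal K/\mathcal K'$ is a skyscraper sheaf placed in degree $1$. So $H^2(\mathcal K)=0$, the stack $\mathcal H$ is smooth, and we have an exact sequence
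$$0\to H^1(\mathcal K')\to H^1(\mathcal K)\to\bigoplus_{j=1}^N(\mathfrak g_{\alpha}\oplus\mathfrak g_{-\alpha})\to0,$$
where $\pm\alpha$ depends on the node.

The normal space to $\Sigma$ at $\theta(x_j)$ is $\mathfrak s=k\alpha^\vee\oplus\mathfrak g_\alpha\oplus\mathfrak g_{-\alpha}$. By Lemma 2.1.2(i), moving $x'_j$ produces the direction $\alpha^\vee$. By the exact sequence, deforming $(E,\theta)$ produces the remaining directions. So the equations of $\mathcal N$ are transversal, and its tangent space is $H^1(\mathcal K')$.

By Riemann–Roch this space has dimension $\ell(n+|\Phi|)-2N$. By Lemma 3.1.1 and (2.3.2), this equals $\dim B+\delta$. □

**PROPOSITION 3.3.2.** — *The morphism $f$ is flat along $\mathcal N_0$, and $\mathcal N_0$ is a local complete intersection of pure dimension $\delta$. If $\mathbf P=\mathbf P_0$, then $f$ is smooth on a dense open subset of $\mathcal N_0$, and $\mathcal N_0$ is reduced.*

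*Proof*: Take first $\mathbf P=\mathbf P_0$, so that $B^{\mathbf P}=B$. Let $X^{\rm reg}$ be the open set where $\mathrm{Ad}(g^{-1})\gamma$ is regular modulo $u$. It is not empty, because $\gamma$ is conjugate to $\epsilon(\chi(\gamma))$.

At its points, (1.1.2) shows that the cokernel of $\mathcal K'$ is $\mathcal A'$ at $0$ as well. So $df:H^1(\mathcal K')\to H^0(\mathcal A')$ is surjective. Thus $f$ is smooth there, and $X^{\rm reg}$ has dimension $\delta$.

The map $X^{\mathbf I}\to X^{\mathbf P_0}$ is surjective. It is finite over $X^{\rm reg}$, and its other fibers have positive dimension. By Lemma 1.2.1(ii), we get $\dim X^{\mathbf I}=\delta$, and the complement of $X^{\rm reg}$ has dimension less than $\delta$.

For any $\mathbf P$, the map $X^{\mathbf I}\to X^{\mathbf P}$ is surjective, so $\dim\mathcal N_0\le\delta$. The source and target of $f$ are smooth, and their dimensions differ by $\delta$. Hence $\mathcal N_0$ is cut out by a regular sequence, it has pure dimension $\delta$, and $f$ is flat along it.

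For $\mathbf P_0$, it follows that $X^{\rm reg}$ is dense. So $\mathcal N_0$ is Cohen–Macaulay and generically smooth, hence reduced. □

*Remark 3.3.3*: This argument recovers Bezrukavnikov's dimension formula [Be] and the density of the regular locus ([La], Corollary 2.2.2, for $\mathrm{GL}(n)$; [Ng] §4.16 for split groups).

### 3.4. Proof of Theorem 1.3.1

We work over the henselization of $B^{\mathbf P}$ at $b_0$. All the objects constructed descend to an étale neighbourhood.

*Properness.* Choose a quasi-compact open substack of $\mathcal N$ containing $\mathcal N_0$, and compactify its coarse space over the base [C-L-O]. Since $\mathcal N_0$ is proper, its image is open and closed in the special fiber of the compactification. So it lifts to an open and closed part of the compactification. This part misses the boundary, because its special fiber does.

We replace $\mathcal N$ by the corresponding open and closed substack. It is proper and has the same special fiber. By section 3.3, it is regular and flat over the base.

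*Removing the automorphisms.* By Proposition 3.2.2 and the topological invariance of the étale site, the $\Pi$-torsor $Z_\xi\to[Z_\xi/\Pi]$ is the pull-back of a $\Pi$-torsor $M_0\to\mathcal N_0$. The morphism $Z_\xi\to M_0$ is then finite, radicial and surjective.

By proper base change [Ol], this torsor extends to a $\Pi$-torsor $M\to\mathcal N$, unique up to isomorphism. The points of $M_0$ have no nontrivial automorphisms. The inertia is finite and unramified, so the same holds on $M$. Thus $M$ is an algebraic space.

*Projectivity.* Consider the line bundle $\mathcal D=\det R\Gamma(C,\mathrm{ad}E)^{-1}$ on $M$. Its pull-back to $X_\xi$ is the pull-back of the Plücker bundle under the map $g\mathbf P\mapsto\mathrm{Ad}(g)\mathfrak p$. This map is injective, because $\mathbf P$ is the stabilizer of $\mathfrak p$. So $\mathcal D$ is ample on each irreducible component of $X_\xi$.

Finitely many of these components map finitely onto $M_0$. Hence $\mathcal D$ is ample on $M_0$, and so it is relatively ample on $M$.

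*The general fiber for $\mathbf P_0$.* Let $b$ be a general point of the base. By Lemma 3.1.1, its section $a'$ is nodal on $C$. Twisting one toral Higgs bundle by $\mathcal T_{Y_{a'}}$-torsors gives a morphism from the stack of these torsors to the stack of toral Higgs bundles with characteristic $a'$.

By Lemma 2.1.2(ii), this morphism is an equivalence on geometric points. By Lemma 2.1.2(iii), $f$ is smooth along $\mathcal N_b$, and the kernel of $df$ is $H^1(\mathfrak t_{Y_{a'}})$. So the morphism is étale, and it identifies $\mathcal N_b$ with a union of components of the stack of torsors.

That stack is an étale gerbe over a smooth commutative group scheme, and the components in question are proper. So each component of $M_b$ is finite étale over an abelian variety. It is therefore an abelian variety of dimension $\delta$.

The connected components of $M$ correspond to those of $M_0$. Each is regular, hence irreducible. Each has a section, passing through a point where $f$ is smooth (Proposition 3.3.2). So each has a geometrically connected generic fiber.

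*The general fiber for any $\mathbf P$.* Choose a point of $\mathfrak t^\sigma$ above $\xi$. The morphism
$$\mathcal N^{\mathbf I}\to\mathcal N^{\mathbf P}\times_{B^{\mathbf P}}B^{\mathbf I}$$
is locally a base change of Grothendieck's map $\widetilde{\mathfrak l}\to\mathfrak l\times_{\mathfrak c_{\mathbf P}}\mathfrak t^\sigma$. So it is proper and surjective with connected fibers, and it is an isomorphism where the residue is regular semisimple. It is compatible with the $\Pi$-torsors, since this is so on the special fibers.

Apply this to $\mathbf P$ and to $\mathbf P_0$. We find that neither the geometric generic fiber of $M$ nor the number of connected components of $M_0$ depends on the parahoric. So for every $\mathbf P$, each connected component of $M$ has an abelian variety as its geometric generic fiber. All its fibers are then connected, by Zariski's connectedness theorem.

Taking the component of $M$ which corresponds to $Z^0$ completes the proof. □

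## 4. LAGRANGIAN FIBRATIONS

### 4.1. Proof of Theorem 1.3.2

We restrict the family of chapter 3 to a subvariety of its base.

Choose a reduced divisor $D$ of degree $\ell+2$ on $C$. We require that it contain $\infty$, that it contain $0$ exactly when $\mathbf P=\mathbf I$, and that it avoid the zeros of $\Delta(a)$ in $U$. Fix an isomorphism $L\cong\omega_C(D)$.

Let $B_\flat\subset B^{\mathbf P}$ be defined by fixing the values of $a'$ at the points of $D$, and also the residue $\xi$ when $\mathbf P=\mathbf I$. Let $\mathcal H_\flat$, $\mathcal N_\flat$ and $M_\flat$ be defined by the same conditions. The morphism $M_\flat\to B_\flat$ is flat and projective with connected fibers, and its special fiber is $M_0$.

At a point $d\in D\setminus\{0\}$, the value $a(d)$ is regular semisimple. Choose a lift $\xi_d$ of it to $\mathfrak t$, or to $\mathfrak t^\sigma$ if $d=\infty$. Every object of $\mathcal H_\flat$ has a unique Iwahori reduction at $d$ with residue $\xi_d$. So $\mathcal H_\flat$ is a twisted cotangent bundle of the stack of torsors with Iwahori level along $D$. Its deformation complex is
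$$\mathcal K_\flat=\bigl[\mathrm{ad}^{\mathbf I}E\to\mathrm{ad}^+E\otimes\omega_C(D)\bigr],$$
where $\mathrm{ad}^+$ is defined by the pro-nilpotent radicals of the Iwahori algebras.

The Killing form makes $\mathcal K_\flat$ its own Serre dual. Near our fiber we have $H^0(\mathcal K_\flat)=0$. So $\mathcal H_\flat$ is smooth there, and its canonical symplectic form is the Serre pairing on $H^1(\mathcal K_\flat)$ (cf. [B-R], [Ma]).

Let $\mathcal K'_\flat\subset\mathcal K_\flat$ be defined at the nodes as before. Its Serre dual $\mathcal K''_\flat\supset\mathcal K_\flat$ is obtained by allowing, in degree $0$, simple poles in the directions $\mathfrak g_{\pm\alpha}$ at the nodes. Since $\alpha(\theta)$ is a uniformizer there, the quotient $\mathcal K''_\flat/\mathcal K'_\flat$ is acyclic. Thus
$$\mathcal K'_\flat\to\mathcal K''_\flat\ \text{ is a quasi-isomorphism.}\tag{4.1.1}$$
This has three consequences.

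*The total space.* By (4.1.1), the space $H^2(\mathcal K'_\flat)$ is dual to $H^0(\mathcal K'_\flat)=0$. The proof of Proposition 3.3.1 then shows that $\mathcal N_\flat$ is smooth along $\mathcal N_0$, with tangent space $H^1(\mathcal K'_\flat)$. By (4.1.1) again, the Serre pairing is nondegenerate on this space. So the pull-back to $M_\flat$ of the symplectic form of $\mathcal H_\flat$ is closed, and it is nondegenerate after shrinking the base.

*The base.* Let $\mathcal A'_\flat\subset\mathcal A'$ be the kernel of evaluation at $D$. The morphism $d\chi:\mathcal K'_\flat\to\mathcal A'_\flat[-1]$ is generically surjective in degree $1$. So $H^1(\mathcal A'_\flat)$ is a quotient of $H^2(\mathcal K'_\flat)=0$. Evaluation at $D$ is therefore smooth on $B$ at $b_0$. Its target has dimension $n\ell+2r_0$, and $B_\flat$ is one of its fibers. By Lemma 3.1.1 and (2.3.2), $B_\flat$ is smooth of dimension $\delta$. Hence $\dim M_\flat=2\delta$.

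*The fibers.* The tangent map $df$ is $H^1(d\chi)$. The Serre transpose of $d\chi$ is a map to $\mathcal K''_\flat$ from a sheaf placed in degree $0$. It lands in the kernel of the differential, which by (4.1.1) lies in $\mathcal K'_\flat$. Its composite with $d\chi$ is zero, because the two are maps of complexes with source and target in different degrees.

This computation is valid at every point near $M_0$. It says that functions pulled back from $B_\flat$ Poisson commute. Since $\dim M_\flat=2\dim B_\flat$, the morphism $M_\flat\to B_\flat$ is a Lagrangian fibration. In characteristic zero its general fiber is smooth. This fiber is connected and projective with trivial tangent bundle, so it is an abelian variety. □

### 4.2. Consequences and limits

**COROLLARY 4.2.1.** — *Let $k=\mathbb C$, and let $\mathbf P$ be as in Theorem 1.3.2. Every connected component of $X$ is homeomorphic to a deformation retract of a holomorphic symplectic manifold of dimension $2\delta$. If $\delta=1$, every connected component of $Z$ is homeomorphic to a Kodaira fiber.*

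*Proof*: Take a neighbourhood of $M_0$ in $M$ which retracts onto $M_0$, and pass to the covering defined by $X\to Z$. For the second assertion, a genus one fibration on a symplectic surface is relatively minimal. □

**COROLLARY 4.2.2.** — *Let $k=\mathbb C$, let $\mathbf P$ be arbitrary, and put $\eta=c_1(\mathcal D)$. There is a filtration $0=P_{-1}\subset\dots\subset P_{2\delta}=H^*(Z,\mathbb Q)$, with $\eta P_i\subset P_{i+2}$, such that*
$$\eta^i:\mathrm{Gr}^P_{\delta-i}H^j(Z,\mathbb Q)\xrightarrow{\ \sim\ }\mathrm{Gr}^P_{\delta+i}H^{j+2i}(Z,\mathbb Q)\qquad(i\ge0).$$

*Proof*: Apply the decomposition theorem and the relative hard Lefschetz theorem [B-B-D] to $f$, and take stalks at $b_0$. □

Yun [Yu 2] obtains a filtration of this kind, with further symmetries, from an ordinary Hitchin fiber. His filtration is defined on the pure part of the centralizer-invariant cohomology of $X^{\mathbf I}$. The one above is defined on all of $H^*(Z)$.

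*Remark 4.2.3*: The homeomorphism of Theorem 1.3.1 cannot be made an isomorphism by choosing another family. For the cusp ([La], Examples 2.2.4) one has $Z^0=\mathbb P^1$, whereas a flat limit of elliptic curves has arithmetic genus one.

*Remark 4.2.4*: Theorem 1.3.2 is false for general parahorics. Let $G$ be split of type $D_4$ over $\mathbb C$, and let $\gamma$ be a general lift of a subregular nilpotent element. Then $X^{\mathbf I}$ consists of five lines, one of each type, arranged according to the affine Dynkin diagram ([K-L] §7).

Let $\mathbf P$ be the minimal parahoric attached to the central vertex. The projection to $X^{\mathbf P}$ contracts the central line. So $Z=X^{\mathbf P}$ consists of four curves through one point. The only Kodaira fiber with four components is a cycle. Hence $Z$ is not homeomorphic to a fiber of a Lagrangian fibration on a smooth surface.
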